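\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\epsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\err}{Err}

\title{Faster Sample Optimal Estimation and Recovery\\ in Sparse FFT via Nulling Filters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sparse FFT problem asks for the $k$ dominant Fourier coefficients of a signal of length $n$, using few samples and little time. For worst case noisy signals the best bounds on these two resources have come from different algorithms. Hassanieh, Indyk, Katabi and Price use $O(k\log n\log(n/k))$ time and as many samples. Kapralov uses $O(k\log n)$ samples and $O(k\log^{4+c}n)$ time, for any constant $c>0$.

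We give one algorithm that improves on both. At polynomial signal to noise ratio it achieves the $\ell_2/\ell_2$ guarantee with $O(k\log(n/k))$ nonadaptive samples, for every $k\le n/2$, in time $O(k\log(n/k)\cdot(\log k+\sqrt{\log n}))$. It needs no estimate of the noise level. We also estimate $k$ prescribed coefficients from $O(k)$ samples in $O(k\log n)$ time.

Filters with short support leak energy between buckets, and earlier sample efficient algorithms remove the leakage gradually. We show that most dominant coefficients admit a short filter that cancels the other dominant coefficients outright, and that regularized least squares problems of logarithmic dimension perform essentially as well as this unknown filter.
\end{abstract}

\section{Introduction}

When most of the energy of a signal lies in $k$ Fourier coefficients, one can approximate its transform after reading a small part of the signal. Such an algorithm is judged by the number of samples it reads and by its running time. As in~\cite{K17}, we use the equivalent formulation in which one samples $\widehat x\in\C^n$ and approximates $x$, and we take $n$ to be a power of two. We study the two problems of that paper: \emph{estimation}, where the positions of the large coefficients are given, and \emph{recovery}, where they are not.

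\paragraph{Our results: estimation.}
Given a set $S$ of $k$ indices, the task is to approximate $x_S$ with an error that is small compared with the energy on the complement $\overline S$.

\begin{theorem}\label{thm:est}
Let $\eps,\delta\in(0,1)$, $x\in\C^n$ and $|S|=k$. There is a randomized algorithm that reads $O(k/\eps)$ entries of $\widehat x$, chosen independently of $x$ and $S$, runs in time $O(\frac k\eps\log\frac n\delta)$, and with probability at least $4/5$ returns $x'$ with
\[
\|(x-x')_S\|_2^2\le\eps\|x_{\overline S}\|_2^2+\delta\|x\|_2^2 .
\]
\end{theorem}

With arbitrary linear measurements this is the set query problem of Price~\cite{Price}. With Fourier measurements, Kapralov~\cite[Theorem~1.1]{K17} obtained $O(k/\eps)$ samples and $O(\frac k\eps\log^{3+c}n)$ time. Gao, Song and Sun~\cite{GSS} reduced the time to $O(\frac k\eps\log\frac n\delta)$, but used that many samples. The algorithm of~\cite{GSSWZ} uses $O(k/\eps)$ samples in any dimension and time polynomial in $k$. Theorem~\ref{thm:est} attains the best of these sample and time bounds together.

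\paragraph{Our results: recovery.}
Let $\err_k(x)=\min_{k\text{-sparse }y}\|x-y\|_2$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\eps,\delta\in(0,1)$, $1\le k\le n$ and $x\in\C^n$. There is a randomized algorithm that reads $O(\frac k\eps\log\frac{2n}k)$ entries of $\widehat x$ nonadaptively and with probability at least $4/5$ returns an $O(k)$-sparse $x'$ with
\[
\|x-x'\|_2^2\le(1+\eps)\err_k^2(x)+\delta\|x\|_2^2 .
\]
Its running time is $O(\frac k\eps\log\frac{2n}k\log\frac n\delta)$. If $\delta\ge n^{-O(1)}$, its running time is also
\[
O\Big(\frac k\eps\log\frac{2n}k\cdot\Big(\log\frac{2k}\eps+\sqrt{\log n}\Big)\Big).
\]
\end{theorem}

The sample bounds in both theorems are independent of $\delta$. The theorems of~\cite{K17} assume $\eps>1/n$ and a polynomially bounded signal to noise ratio (SNR). Under those assumptions $\delta=n^{-O(1)}$ absorbs the additive terms, so our theorems contain both main theorems of~\cite{K17}. The recovery algorithm there also takes a constant factor estimate of $\err_k(x)$ as input, which ours does not need.

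The table lists the earlier bounds for constant $\eps$ and polynomial SNR, omitting constant factors.
\begin{center}
\begin{tabular}{lll}
\hline
&Samples&Time\\ \hline
Hassanieh et al.~\cite{HIKP}&$k\log n\log(n/k)$&$k\log n\log(n/k)$\\
Indyk, Kapralov, Price~\cite{IKP}&$k\log n(\log\log n)^{O(1)}$&$k\log^2n(\log\log n)^{O(1)}$\\
Indyk, Kapralov~\cite{IK}&$k\log n$&$n\log^3n$\\
Kapralov~\cite{K17}&$k\log n$&$k\log^{4+c}n$\\
Theorem~\ref{thm:main}&$k\log(n/k)$&$k\log(n/k)(\log k+\sqrt{\log n})$\\ \hline
\end{tabular}
\end{center}
Nonadaptive algorithms need $\Omega(k\log(n/k))$ samples, at least when $k\log n=o(n)$~\cite{DIPW,PW}. For $k=n^{1-o(1)}$ we know of no earlier Fourier sampling algorithm that meets this bound, whatever its running time. Our time bound is never larger than that of~\cite{HIKP}, and it is asymptotically smaller for $k=n^{o(1)}$. Work since~\cite{K17} has mostly concerned high dimensions. There $O(k\log k\log n)$ samples suffice, with nearly linear time~\cite{NSW} or, by a recent result of Cheraghchi and Lyu~\cite{CL}, with time polynomial in $k\log n$. Those papers also give coordinatewise guarantees, which we do not address.

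Running times count exact arithmetic operations. We do not analyze rounding errors, and our constants are far too large for practical use. We use only the classical $O(N\log N)$ bound for the FFT, and not the small saving announced in~\cite{OAI}.

\paragraph{The standard approach and where it loses.}
Sparse recovery algorithms in the style of~\cite{GLPS} hash the coordinates into $O(k)$ buckets, recover most of the large ones, subtract them and repeat with a smaller $k$. In the Fourier setting a bucket is a filter. A filter with negligible leakage takes about $k\log n$ samples, which is the extra factor in~\cite{HIKP}. A filter with $O(k)$ samples lets a huge coefficient drown smaller ones in distant buckets. The algorithms of~\cite{IK,K17} therefore go over the same samples about $\log n$ times, lowering the SNR by a constant factor each time.

\paragraph{Our techniques: nulling filters.}
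A filter only has to be negligible at the other large coefficients. We prove that for most large coefficients there is a filter on $O(k)$ samples that passes this coefficient, cancels the others, and collects about as much noise as an ordinary bucket. The difficulty is that Fourier hashing gives only a pairwise collision bound, so the other coefficients may be badly clustered. Lemma~\ref{lem:poly} handles arbitrary clustering by a dimension count and Harnack's inequality. A related stability phenomenon for nodes outside a cluster is known in super-resolution~\cite{BGY}. Here we need constants that are independent of the number of nodes.

\paragraph{Our techniques: least squares in bands.}
In recovery the nulling filter is unknown. We apply a sharp filter with only about $k/\log n$ buckets, which we call \emph{bands}. This costs $O(k)$ samples and leaves problems of dimension $O(\log n)$. In each band we use regularized forms of two classical spectral estimators, those of Capon~\cite{Capon} and of Li and Stoica~\cite{LS}. The nulling filter appears only in the analysis, as a feasible solution. Comparing a fitted filter with an oracle filter is also the principle behind structure-blind denoising~\cite{OHJN}. Prony-type methods have been applied inside buckets before~\cite{GHIKPS,HKPV,PTV}, though not with worst case $\ell_2/\ell_2$ guarantees.

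The errors of a fitted filter are not independent across measurements. We therefore locate coefficients with a code that corrects adversarial errors, built from the Chinese remainder codes of~\cite{GRS}. Location by codes and by residues goes back to~\cite{GLPS} and~\cite{Iwen}. The outer plan of first reaching constant SNR and then running a cleanup step follows~\cite{IKP,K17}.

\paragraph{Significance for future work.}
Lemma~\ref{lem:poly} moves the zeros of a univariate polynomial. A multivariate replacement would be the main step towards the same bounds in any fixed dimension. It also remains open whether $O(k\log n)$ time is possible for noisy signals.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up the measurements, and Section~\ref{sec:null} proves the main technical lemma. Sections~\ref{sec:est} and~\ref{sec:rec} prove Theorems~\ref{thm:est} and~\ref{thm:main}. The appendices supply three computational subroutines.

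\section{Preliminaries and basic notation}\label{sec:prelim}

Indices lie in $\Z_n$, logarithms are binary, and $\|\cdot\|$ is the Euclidean or operator norm. Let $\T=\mathbb R/\Z$ and $e(\theta)=\exp(2\pi\mathbf i\theta)$, and let $|\theta|_\circ$ be the distance from $\theta$ to $\Z$. With the unitary normalization of $\widehat x$, a \emph{sample} is a value
\[
X(t)=\sqrt n\,\widehat x_{-t}=\sum_jx_je(jt/n).
\]
Complex arithmetic, comparisons, square roots, $e(\cdot)$ and operations on $O(\log n)$-bit integers have unit cost.

If $k/\eps=\Omega(n)$, a full FFT proves both theorems. We therefore assume that $k/\eps$ is at most a sufficiently small constant times $n$. Every bucket count $B$ below will then be a power of two with $B\le n$. We also assume that the input is nonzero, since our algorithms return zero on zero input.

The constant $\eta>0$ is a sufficiently small power of two. The \emph{precision} $F=\Theta(\log(n/\delta))$ is a power of two. Its implied constant is large and is chosen last, and in particular $2^{F/2}\ge64n^2$. We write $L_s=\log(2n/s)$.

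Our subroutines run on residual signals, whose samples are known only approximately. Within a subroutine we call the current signal $x$.

\begin{definition}[Admissible pair]
A set $S$ and a number $E>0$ are \emph{admissible} for $x$ if $\|x_{\overline S}\|^2\le E$, $\|x\|_1\le2^{F/4}\sqrt E$, and every sample is supplied with error at most $2^{-F/2}\sqrt E$.
\end{definition}

The algorithms never know $E$.

\subsection{Windows and pseudorandom permutations}

A \emph{window} is the sequence $X(a+\sigma t)$, where $t$ ranges over an interval. The step $\sigma\in\Z_n$ is uniformly random and odd, and the start $a$ is uniform in $\Z_n$ given $\sigma$. The \emph{position} of $j$ is $\theta_j=\sigma j/n\in\T$. For $i\ne j$ and $t\ge0$, Lemma~3.6 of~\cite{HIKP1} states that
\begin{equation}\label{eq:pair}
\Pr[|\theta_i-\theta_j|_\circ\le t]\le4t .
\end{equation}
Consequently $\omega_{ij}=\min\{1,1/(B|\theta_i-\theta_j|_\circ)\}$ satisfies
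\begin{equation}\label{eq:omega}
\E\,\omega_{ij}^2\le\int_0^1\frac4{B\sqrt u}\,du=\frac8B .
\end{equation}
For vectors $c_j$ that do not depend on $a$, orthogonality of characters gives
\begin{equation}\label{eq:orth}
\E_a\Big\|\sum_je(aj/n)c_j\Big\|^2=\sum_j\|c_j\|^2 .
\end{equation}
The kernel $D_q(\phi)=\frac1q\sum_{t=0}^{q-1}e(t\phi)$ satisfies $|D_q(\phi)|\le\min\{1,1/(2q|\phi|_\circ)\}$. Hence
\begin{equation}\label{eq:dir}
|D_q(\phi-\phi_0)|\le2\min\{1,1/(q|\phi|_\circ)\}\qquad\text{if }|\phi_0|_\circ\le1/q .
\end{equation}

The \emph{cells} are the arcs $[t\eta/B,(t+1)\eta/B)$, $t\in\Z$. For a cell with left endpoint $\phi$, let
\[
o(a,\phi)=\frac1B\sum_{t=0}^{B-1}X(a+\sigma t)e(-t\phi).
\]
One FFT computes these values for all cells in time $O(B\log B)$.

\begin{lemma}[Plain hashing]\label{lem:plain}
Let $(\emptyset,E)$ be admissible and let $\phi$ be the left endpoint of the cell of $\theta_i$. Then $w_i=o(a,\phi)e(-ai/n)/D_B(\theta_i-\phi)$ satisfies $\E|w_i-x_i|^2=O(E/B)$.
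\end{lemma}
\begin{proof}
Up to an error of $\sqrt E/n$ we have $o(a,\phi)=\sum_jx_je(aj/n)D_B(\theta_j-\phi)$. Here $|D_B(\theta_i-\phi)|\ge1/2$, and $|D_B(\theta_j-\phi)|\le2\omega_{ij}$ for $j\neq i$ by~\eqref{eq:dir}. Apply~\eqref{eq:orth} and~\eqref{eq:omega}.
\end{proof}

\subsection{Bands and their Hankel matrices}\label{sec:bands}

Let $m=\min\{B,F\}$ and $\Delta=B/m$. Suppose first that $\Delta\ge2$. Band $b\in\{0,\dots,4\Delta-1\}$ has centre $\phi_b=b/(4\Delta)$, \emph{core} $[\phi_b-\frac1{8\Delta},\phi_b+\frac1{8\Delta})$, and members $J_b=\{j:|\theta_j-\phi_b|_\circ\le\frac1{4\Delta}\}$.

We use a standard flat filter (compare~\cite{HIKP1,IKP}). Put $q=16\Delta$, and let $G$ be the convolution of the indicator of $\{|\theta|_\circ\le3/q\}$ with the probability density proportional to $|D_q|^{2F}$. The polynomial $D_q^F$ has at most $Fq$ coefficients and they sum to one, so $\int|D_q|^{2F}\ge1/(Fq)$. The part of this integral over $|\theta|_\circ\ge1/q$ is at most $2\cdot4^{-F}/(q(2F-1))$. Thus the density has mass at most $2^{-F}$ there, and
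\[
0\le G\le1,\qquad G(\theta)\ge1-2^{-F}\ \text{ if }|\theta|_\circ\le\tfrac1{8\Delta},\qquad G(\theta)\le2^{-F}\ \text{ if }|\theta|_\circ\ge\tfrac1{4\Delta}.
\]
Moreover $G(\theta)=\sum_{|p|\le16B}\widehat G_pe(p\theta)$ with $|\widehat G_p|\le1$. The coefficients are found by $2F$ running sums, in time $O(BF)$.

If $\Delta=1$, there is a single band with core $\T$. All indices are its members, and $G\equiv1$.

In both cases an index is a member of at most three bands. Its \emph{home band} is the one whose core contains its position. Put $\psi_j=\Delta\theta_j\in\T$. Two members of one band satisfy
\begin{equation}\label{eq:stretch}
m|\psi_i-\psi_j|_\circ=B|\theta_i-\theta_j|_\circ .
\end{equation}

Take $L$ windows with a common step $\sigma$ and starts $a_1,\dots,a_L$. Each start is uniform given $\sigma$, but the starts may be correlated. For band $b$ and $0\le t\le2m-2$ define
\[
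y_\ell(t)=\sum_p\widehat G_pe(-p\phi_b)X(a_\ell+\sigma(p+t\Delta))=\sum_jG(\theta_j-\phi_b)\,x_j\,e(a_\ell j/n)\,e(t\psi_j).
\]
The second equality holds for exact samples. Each window has length $O(B)$, and it yields these values for all bands in time $O(B\log B)$. Indeed, for each residue of $p$ modulo $4\Delta$ the partial sums form a convolution of length $O(m)$, and then an FFT of length $4\Delta$ for each $t$ finishes the computation.

The \emph{band matrix} $Y=Y_b\in\C^{m\times mL}$ and the unit vectors $v(\psi)\in\C^m$ and $u_j\in\C^{mL}$ are given, for $0\le r,t<m$, by
\[
Y_{r,(\ell,t)}=\frac{y_\ell(r+t)}{m\sqrt L},\qquad v(\psi)_r=\frac{e(r\psi)}{\sqrt m},\qquad (u_j)_{\ell,t}=\frac{e(-a_\ell j/n-t\psi_j)}{\sqrt{mL}} .
\]
Write $v_j=v(\psi_j)$, and note that $\|v'\|\le2\pi m$ and $\|v''\|\le(2\pi m)^2$. When we discuss an index $i$, the matrix $Y$ and the set $J$ are those of its home band. For admissible $(S,E)$,
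\begin{equation}\label{eq:dec}
Y=x_iv_iu_i^*+R_i,\qquad R_i=\sum_{j\in J\setminus\{i\}}G_jx_jv_ju_j^*+N_i,\qquad 0\le G_j\le1,\quad\|N_i\|_\Fr\le\frac{\sqrt E}n .
\end{equation}
To see this, replace the gain of $i$ by one and the gains of nonmembers by zero. This and the sample errors change each $y_\ell(t)$ by at most $2^{-F}\|x\|_1+33B\,2^{-F/2}\sqrt E\le\sqrt E/n$.

In the same way $\|Y_b\|_\Fr\le\|x_{J_b}\|_1+\sqrt E/n$. Suppose that the positions in $\supp\chi$ are more than $1/B$ apart, and that $|\chi_i|\le2\|Y\|_\Fr$ for each $i$. A core holds at most $m$ of these positions, so
\begin{equation}\label{eq:growth}
\|\chi\|_1\le2m\sum_b\|Y_b\|_\Fr\le8F(\|x\|_1+\sqrt E).
\end{equation}

\section{Nulling filters}\label{sec:null}

The matrix $R_i$ in~\eqref{eq:dec} may be far larger than $x_i$. This section shows that for most $i\in S$ it can be suppressed from the left and from the right, whatever the magnitudes in $x_S$.

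\subsection{Main definitions}

A \emph{measurement with parameters} $s\ge1$ and $\gamma\in(0,1/2]$ is the construction of Section~\ref{sec:bands} with $B$ the least power of two that is at least $C_0s\gamma^{-3}$. Here $C_0$ is a large constant depending on $\eta$. In its analysis we write
\[
\nu^2=\eta^4\gamma E/s\ \ge\ E/B .
\]

\begin{definition}[Resolved index]\label{def:res}
An index $i\in S$ is \emph{separated in $S$} if $|\theta_i-\theta_j|_\circ>1/B$ for all other $j\in S$. It is \emph{resolved} if it is separated in $S$ and there are vectors $g,\tilde g\in\C^m$ and $h\in\C^{mL}$, each of norm at most $1+\eta$, such that
\begin{description}
\item[(1)] $g^*v_i=u_i^*h=1$, and $g^*v_j=0$ for all other $j\in S\cap J$;
\item[(2)] $\tilde g^*v_i=0$ and $|\tilde g^*v'(\psi_i)|\ge m/2$;
\item[(3)] $\|R_i^*g\|$, $\|R_i^*\tilde g\|$ and $\|R_ih\|$ are at most $\nu$.
\end{description}
\end{definition}

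\begin{lemma}[Main technical lemma]\label{lem:res}
Let $(S,E)$ be admissible with $|S|\le s$. In a measurement with parameters $s,\gamma$ and any number of windows, the expected number of unresolved indices of $S$ is at most $\gamma s$.
\end{lemma}

\subsection{Existence of nulling polynomials}

\begin{lemma}\label{lem:poly}
There is a constant $A=A(\eta)$ with the following property. Let $m,K\ge1$ and let $\Psi\subset\T$ be finite. Call $\psi\in\Psi$ \emph{isolated} if all other points of $\Psi$ are at distance more than $AK^2/m$ from it. For all but at most $|\Psi|/K$ isolated points $\psi$, there is a polynomial $P$ of degree at most $\eta m/2$ with
\[
P(e(\psi))=1,\qquad P(e(\psi'))=0\ \text{ for }\psi'\in\Psi\setminus\{\psi\},\qquad\max_{|z|=1}|P(z)|\le1+\eta/2 .
\]
\end{lemma}
\begin{proof}
If $AK^2/m\ge1/2$, an isolated point is the only point of $\Psi$, and $P=1$ works. Otherwise let $d=\lceil8m/(AK)\rceil$. Then $16K<d\le9m/(AK)$, and isolated points are more than $8K/d$ away from all other points.

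\emph{A polynomial that is large near $\psi$.} Let $V$ be the space of polynomials of degree less than $d$ that vanish on all of $e(\Psi)$, with the $L^2(\T)$ norm. Define
\[
\kappa(\phi)=\max\{|p(e(\phi))|^2:p\in V,\ \|p\|_{L^2}\le1\}.
\]
By Cauchy--Schwarz, $\kappa\le d$. Since $\kappa$ is the sum of the squared moduli of an orthonormal basis of $V$, we have $\int\kappa=\dim V\ge d-|\Psi|$. Thus $\{\kappa<d/2\}$ has measure at most $2|\Psi|/d$. The arcs of radius $K/d$ around isolated points are disjoint, so at most $|\Psi|/K$ of them lie inside this set. Their centres are the exceptions.

Fix any other isolated point and rotate so that $\psi=0$. Let $r=4\pi K/d$. After scaling by $d^{-1/2}$ we obtain $p\in V$ and a point $z'$ with
\[
|p|\le1\text{ on the unit circle},\qquad|p(z')|\ge1/2,\qquad|z'-1|\le r/2 .
\]

\emph{Removing the zeros near $\psi$.} Let $\mathbb D=\{z:|z-1|<r\}$. The other points of $e(\Psi)$ are at distance more than $32K/d>r$ from $1$, so they lie outside $\mathbb D$. The maximum principle, applied to $p$ and to its reversal, gives $|p(z)|\le\max\{1,|z|\}^d$. Hence $|p|\le M:=\exp(4\pi K)$ on $\overline{\mathbb D}$.

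For every zero $\zeta\in\mathbb D$ of $p$, with multiplicity, replace the factor $z-\zeta$ by $r-\overline{(\zeta-1)}(z-1)/r$. The new factor has no zero in $\mathbb D$. Its modulus equals that of the old factor on $\partial\mathbb D$, is larger inside, and is smaller outside. The resulting polynomial $\tilde p$ has degree less than $d$, vanishes on $e(\Psi)\setminus\{1\}$, and has no zero in $\mathbb D$. It satisfies $|\tilde p(z')|\ge1/2$, and $|\tilde p|\le M$ both on $\mathbb D$ and on the unit circle.

The function $H=\ln(M/|\tilde p|)$ is nonnegative and harmonic in $\mathbb D$. Harnack's inequality says that $H(z)\ge\frac{1-t}{1+t}H(1)$ for $t=|z-1|/r<1$. It follows that $H(1)\le3H(z')\le3(4\pi K+\ln2)\le40K$, and that $H(1)-H(z)\le2tH(1)\le7d|z-1|$. So $P_0=\tilde p/\tilde p(1)$ satisfies
\[
|P_0|\le\exp(40K)\text{ on the unit circle},\qquad|P_0(z)|\le\exp(7d|z-1|)\text{ in }\mathbb D .
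\]

\emph{Damping.} Let $q=\lceil100d/\eta\rceil$ and $P(e(\phi))=P_0(e(\phi))D_q(\phi)^{\lceil60K\rceil}$. For $|\phi|_\circ\le1/q$ we get $|P|\le\exp(14\pi d/q)\le1+\eta/2$. For $|\phi|_\circ\ge1/q$ we get $|P|\le\exp(40K)2^{-60K}\le1$. The degree of $P$ is at most an absolute constant times $Kd/\eta\le9m/(A\eta)$, which is at most $\eta m/2$ for large $A$.
\end{proof}

\subsection{Proof of the main technical lemma (Lemma~\ref{lem:res})}

\begin{proof}
Let $K=9/\gamma$. Discard $i\in S$ if another index of $S$ has its position within $AK^2/B$ of $\theta_i$. By~\eqref{eq:pair}, this discards at most $4AK^2s^2/B\le\gamma s/3$ indices in expectation. Next apply Lemma~\ref{lem:poly} to $\{\psi_j:j\in S\cap J_b\}$ for each band and discard the exceptions. There are at most $3s/K=\gamma s/3$ of them.

A surviving $i$ is separated in $S$, and by~\eqref{eq:stretch} the point $\psi_i$ is isolated in its home band. So it has a polynomial $P$ as in Lemma~\ref{lem:poly}. Survival and $P$ depend only on $S$ and $\sigma$. Let $q=m-\lfloor\eta m/2\rfloor$ and define $g,\tilde g,h$ by
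\begin{gather*}
g^*v(\psi)=P(e(\psi))D_q(\psi-\psi_i),\qquad\tilde g^*v(\psi)=P(e(\psi))D_q(\psi-\psi_i-1/q),\\
h_{\ell,t}=e(-a_\ell i/n)\,\overline{g_t}/\sqrt L .
\end{gather*}
Both polynomials have degree less than $m$, so this is well defined. By Parseval, the three squared norms are at most $(1+\eta/2)^2m/q\le(1+\eta)^2$. Also
\begin{equation}\label{eq:uh}
u_j^*h=(g^*v_j)\cdot\frac1L\sum_\ell e(a_\ell(j-i)/n).
\end{equation}
This proves (1). Property (2) follows from $D_q(-1/q)=0$ and $|D_q'(-1/q)|=\pi/\sin(\pi/q)\ge q$.

For (3), the terms $j\in S$ of $R_i$ vanish in all three products. For $j\in J\setminus S$, equations~\eqref{eq:dir} and~\eqref{eq:stretch} give $|g^*v_j|,|\tilde g^*v_j|=O(\omega_{ij})$. Apply~\eqref{eq:orth} to each of the $L$ blocks of $(R_i-N_i)^*g$ and $(R_i-N_i)^*\tilde g$. By~\eqref{eq:uh}, $(R_i-N_i)h$ is an average over $\ell$, so we apply convexity and then~\eqref{eq:orth} to each term. With the bound on $N_i$ this gives
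\[
\E\big[\|R_i^*g\|^2+\|R_i^*\tilde g\|^2+\|R_ih\|^2\,\big|\,\sigma\big]=O\Big(\sum_{j\notin S}|x_j|^2\omega_{ij}^2+E/n^2\Big).
\]
The right side has mean $O(E/B)$ by~\eqref{eq:omega}. By Markov's inequality, the probability that $i$ survives and violates (3) is $O(E/(B\nu^2))\le\gamma/3$ for large $C_0$. The three losses sum to at most $\gamma s$.
\end{proof}

\section{Sample efficient estimation}\label{sec:est}

\subsection{Algorithm and overview of analysis}

Both algorithms first reach constant SNR by a sequence of rounds.

\begin{definition}[Round]
A \emph{round} is a randomized procedure with parameters $s\geq1$ and $\gamma\in(0,1/2]$. It reads windows of length $O(s\gamma^{-40})$ and returns $\chi$ with $\|\chi\|_0=O(s\gamma^{-40})$. Whenever $(S,E)$ is admissible and $|S|\le s$, we require that $\|\chi\|_1\le8F(\|x\|_1+\sqrt E)$, and that there are a random set $S'$ and a random number $\xi\ge0$ with
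\[
\|(x-\chi)_{\overline{S'}}\|^2\le\|x_{\overline S}\|^2+\xi,\qquad\E|S'|=O(\gamma s),\qquad\E\xi=O(\gamma E).
\]
\end{definition}

In estimation a round is given $S$ and passes $S'$ to the next round. In recovery these sets appear only in the analysis. For a small constant $\gamma_0$ define
\[
\gamma_{r+1}=\gamma_r^{85/84},\qquad s_r=k(\gamma_r/\gamma_0)^{42},\qquad d_r=\log(1/\gamma_r).
\]
The numbers $d_r$ grow geometrically, and
\begin{equation}\label{eq:sched}
s_{r+1}=s_r\sqrt{\gamma_r},\qquad s_r\gamma_r^{-41}=O(k\gamma_r),\qquad L_{s_r}\le L_k+42d_r .
\end{equation}

\begin{algorithm}[h]
\caption{\textsc{ReduceSNR}}
\begin{algorithmic}[1]
\State $\chi\gets0$
\For{$r=0,1,\dots$ while $s_r\ge1$}
\State Run a round with parameters $s_r,\gamma_r$ on $x-\chi$, using fresh randomness
\State Add its output to $\chi$
\EndFor
\State \textbf{return} $\chi$
\end{algorithmic}
\end{algorithm}

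Round $r$ obtains its samples of $x-\chi$ from the following lemma with $H=1/\gamma_r$. The proof is in Appendix~\ref{app:sub}.

\begin{lemma}\label{lem:sub}
Let $2\le H\le2^F$. A window of $W$ samples of a known vector $\chi$ can be computed to within $2^{-F}\|\chi\|_1$ in time $O\big(WH\log(WH)+(WH+\|\chi\|_0)\sqrt{F/\log H}\big)$.
\end{lemma}

\begin{lemma}\label{lem:iter}
Let $|S_0|\le k$ and $E=2(\|x_{\overline{S_0}}\|^2+\delta\|x\|^2)$. The output of \textsc{ReduceSNR} is $O(k)$-sparse, and with probability at least $99/100$ the pair $(\emptyset,E)$ is admissible for $x-\chi$.
\begin{description}
\item[(a)] If each round reads one window, there are $O(k)$ samples, and subtracting $\chi$ from them takes total time $O(kF)$.
\item[(b)] If round $r$ reads $O(L_{s_r})$ windows, there are $O(kL_k)$ samples, and subtraction takes total time $O(kL_k(\log2k+\sqrt F)+kF)$.
\end{description}
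\end{lemma}
\begin{proof}
The sparsity and sample bounds follow from~\eqref{eq:sched} and $\sum_r\gamma_rd_r=O(1)$. An executed round has $d_r\le d_0+\log k\le F$, so there are $O(\log F)$ rounds. Subtraction costs $O(k\gamma_r\log2k+k\sqrt{F/d_r})$ per window of round $r$. The time bounds follow because $\sum_rd_r^{-1/2}=O(1)$ and $\sum_rd_r^{1/2}=O(\sqrt F)$.

Let $x^{(r)}$ be the residual before round $r$, and let $S_{r+1}$ and $\xi_r$ be the set and number provided by that round. We maintain that $(S_r,E)$ is admissible for $x^{(r)}$ and $|S_r|\le s_r$. Given this, Markov's inequality shows that $|S_{r+1}|\le s_{r+1}$ and $\xi_r\le\sqrt{\gamma_r}E$, except with probability $O(\sqrt{\gamma_r})$. For small $\gamma_0$ these probabilities sum to at most $1/100$, and $\sum_r\sqrt{\gamma_r}\le1/2$. The energy outside $S_r$ starts below $E/2$, so it stays below $E$.

Each round multiplies $\|x^{(r)}\|_1+\sqrt E$ by at most $9F$. By the choice of $F$,
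\[
\|x^{(r)}\|_1\le(9F)^{O(\log F)}\cdot2\sqrt{nE/\delta}\le2^{F/4}\sqrt E .
\]
Hence $\|\chi\|_1\le2^{F/2}\sqrt E$ throughout, and the errors in Lemma~\ref{lem:sub} are at most $2^{-F/2}\sqrt E$. This maintains admissibility. At termination $s_r<1$, so $S_r$ is empty.
\end{proof}

\subsection{A round with known support}

\begin{lemma}\label{lem:known}
There is a round that is given $S$, returns $S'\subseteq S$ along with $\chi$, reads one window, and takes time $O(s\gamma^{-3}F)$.
\end{lemma}
\begin{proof}
Take a measurement with parameters $s,\gamma$ and one window. For $i\in S$, let $g_i$ minimize
\[
\|g\|^2+4^F\sum_{j\in(S\cap J)\setminus\{i\}}|g^*v_j|^2\qquad\text{subject to }g^*v_i=1 .
\]
Accept $i$ if it is separated in $S$ and the minimum is at most $4$, and in that case set $\chi_i=g_i^*Yu_i$. All other entries of $\chi$ are zero, and $S'$ is the set of rejected indices.

Resolved indices are accepted by Definition~\ref{def:res}(1), so $\E|S'|\le\gamma s$. The bound on $\|\chi\|_1$ is~\eqref{eq:growth}. For accepted $i$ the error is $g_i^*R_iu_i$. The terms $j\in S$ of $R_i$ contribute at most $2^{1-F}\|x\|_1$ to it, and $N_i$ contributes at most $2\sqrt E/n$. For $j\in J\setminus S$ we have $|g_i^*v_j|\le2$ and $u_j^*u_i=e(a(j-i)/n)D_m(\psi_j-\psi_i)$, whose modulus is at most $\omega_{ij}$. Neither $g_i$ nor acceptance depends on $a$. So~\eqref{eq:orth} and~\eqref{eq:omega} show that the total squared error $\xi$ on accepted indices has mean $O(sE/B)=O(\gamma E)$.

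For the running time, let $\Gamma=I+4^F\sum_{j\in S\cap J}v_jv_j^*$. Then $g_i=\Gamma^{-1}v_i/(v_i^*\Gamma^{-1}v_i)$, and the minimum is $1/(v_i^*\Gamma^{-1}v_i)-4^F$. The matrices $\Gamma$ are Toeplitz, and their first columns take total time $O(sm)$. By Lemma~\ref{lem:la}(a), the rest costs $O(m^2)$ per band and $O(m)$ per index. Separation is checked by sorting. The total is $O(BF)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:est}}

\begin{proof}
Run \textsc{ReduceSNR} with the round of Lemma~\ref{lem:known} and $S_0=S$, aborting if some $|S_r|$ exceeds $s_r$. By Lemma~\ref{lem:iter}(a) and~\eqref{eq:sched}, this takes $O(k)$ samples and time $O(kF)$.

Apply Lemma~\ref{lem:plain} to $x-\chi$ with a fresh window and $B=\Theta(k/\eps)$, using Lemma~\ref{lem:sub} with $H=2$. Return $x'=\chi+w_S$. This takes $B$ samples and time $O(BF)$. If \textsc{ReduceSNR} succeeded, then $\E\|(x-x')_S\|^2=O(kE/B)\le\eps E/20$. So with probability at least $9/10$ the squared error is at most $\eps E/2\le\eps\|x_{\overline S}\|^2+\delta\|x\|^2$. All windows depend only on $n,k,\eps,\delta$ and the random choices.
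\end{proof}

\section{Sample efficient recovery}\label{sec:rec}

\subsection{Algorithm and outline of the analysis}

The algorithm is \textsc{ReduceSNR}, with a round that does not know $S$, followed by a cleanup step. The next two lemmas describe these parts. Let
\[
\tau(s)=L_s\log2s+F\min\{L_s,\sqrt F\}.
\]

\begin{lemma}\label{lem:blind}
There is a round that is not given $S$, reads $O(L_s)$ nonadaptively chosen windows, and takes expected time $O(s\gamma^{-40}\tau(s))$.
\end{lemma}

\begin{lemma}[Cleanup]\label{lem:clean}
Let $(\emptyset,E)$ be admissible for $z$, and let $I$ be an unknown set of at most $k'$ indices, where $k\le k'=O(k)$. From $O(L_k)$ nonadaptive windows of length $O(k/\eps)$ one can compute a $2k'$-sparse $z'$ such that $\|z-z'\|^2\le\|z_{\overline I}\|^2+\eps E/2$ with probability at least $9/10$. The expected time is $O(\frac k\eps L_k(\log\frac{2k}\eps+\log F))$.
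\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S_0$ index the $k$ largest entries of $x$. Run \textsc{ReduceSNR} with the round of Lemma~\ref{lem:blind}. Apply Lemma~\ref{lem:clean} to $z=x-\chi$ and $I=S_0\cup\supp\chi$, using Lemma~\ref{lem:sub} with $H=2$, and return $x'=\chi+z'$. Since $\|z_{\overline I}\|\le\err_k(x)$, with probability at least $0.89$ we have
\[
\|x-x'\|^2\le\err_k^2(x)+\eps E/2\le(1+\eps)\err_k^2(x)+\delta\|x\|^2 .
\]
There are $O(kL_k/\eps)$ samples by Lemmas~\ref{lem:iter}(b) and~\ref{lem:clean}.

By~\eqref{eq:sched}, $\tau(s_r)=O(d_r\tau(k))$, so the rounds take expected time $O(k\tau(k))$. With subtraction and cleanup, the expected total is
\[
O\Big(\frac k\eps L_k\Big(\log\frac{2k}\eps+\sqrt F\Big)+kF\min\{L_k,\sqrt F\}\Big).
\]
This is always $O(\frac k\eps L_kF)$. Now let $F=O(\log n)$. If $k\le\sqrt n$, then $kF\sqrt F=O(kL_k\sqrt F)$. If $k>\sqrt n$, then $kFL_k=O(kL_k\log k)$. In both cases the first term dominates, which gives the second time bound. Aborting after a large constant times the bound loses at most $1/100$ in success probability.
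\end{proof}

The round of Lemma~\ref{lem:blind} first locates a list of indices and then estimates their values. Both steps choose a regularization parameter from the same grid. For a measurement with one window, put
\[
M=\max_b\|Y_b\|_\Fr^2,\qquad\Lambda=\{2^tM:t\in\Z,\ -F\le t\le2\}.
\]
Admissibility gives $M\le4\cdot2^{F/2}E$, and hence
\begin{equation}\label{eq:grid}
\min\Lambda\le E/n^2\le\nu^2 .
\end{equation}
If $M=0$, every resolved index has $|x_i|=\|R_ih\|\le\nu$. The procedures below then return the empty list and the zero vector, which meets their guarantees. So we assume $M>0$.

\subsection{Location}

The \emph{rms distance} between $y,y'\in\C^L$ is $\|y-y'\|/\sqrt L$. A \emph{grid point} is a multiple of $1/n$. Appendix~\ref{app:code} proves the following lemma.

\begin{lemma}[Location code]\label{lem:code}
There is an absolute constant $\rho>0$ such that the following holds if $\eta\le\rho$. In expected time $O(L\log2L)$ one can construct integers $\beta_1,\dots,\beta_L$, where $L=O(\log(2n/B))$, and a decoder with running time $O(L\log2L)$. The decoder is given a cell and a vector $o\in\C^L$. If $\theta$ is a grid point of the cell and some complex multiple of $o$ is within rms distance $\rho$ of $(e(\beta_\ell\theta))_\ell$, the decoder returns $\theta$.
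\end{lemma}

Take a measurement with parameters $s,\gamma$ and starts $a_\ell=a+\sigma\beta_\ell$, where $a$ is uniform. Then $e(a_\ell i/n)=e(ai/n)e(\beta_\ell\theta_i)$. For a band matrix $Y$ and $\lambda>0$, let $\Gamma=YY^*+\lambda I$ and consider the ridge regression
\begin{equation}\label{eq:ridge}
f_\lambda(\psi)=\min_c\big(\|Yc-v(\psi)\|^2+\lambda\|c\|^2\big)=\lambda\,v(\psi)^*\Gamma^{-1}v(\psi).
\end{equation}
The minimizer is $c=Y^*\Gamma^{-1}v(\psi)$, and $f_\lambda(\psi)$ is nondecreasing in $\lambda$.

The procedure $\textsc{Scan}(\lambda)$ does the following for each cell that contains a grid point, using the band whose core contains the cell.
\begin{enumerate}
\item Run a binary search over the grid points of the cell, comparing $f_\lambda(\Delta\theta)$ at neighbouring points. The result $\theta^*$ minimizes this function over those points if it is strictly convex on the cell.
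\item With $c$ the minimizer in~\eqref{eq:ridge} at $\psi^*=\Delta\theta^*$, let $o_\ell=\sqrt{L/m}\sum_t\overline{c_{\ell,t}}\,e(-t\psi^*)$.
\item Decode $o$, and report the index whose position is returned, if there is one.
\end{enumerate}

\begin{lemma}\label{lem:scan}
Let $i$ be resolved, with $|x_i|\ge\nu/\eta^2$.
\begin{description}
\item[(a)] For $\theta$ in the cell of $\theta_i$, we have $f_\lambda(\Delta\theta)<1/2$ if $\lambda\le|x_i|^2/4$, and $f_\lambda(\Delta\theta)>1/2$ if $\lambda\ge2|x_i|^2$. This part holds for any choice of starts.
\item[(b)] If $\nu^2/\eta\le\lambda\le\eta^2|x_i|^2$, then $\textsc{Scan}(\lambda)$ reports $i$.
\end{description}
\end{lemma}
\begin{proof}
In this proof the implied constants do not depend on $\eta$. Let $g,\tilde g,h$ be as in Definition~\ref{def:res}. Put $W=(\lambda\Gamma^{-1})^{1/2}$, so that $\|W\|\le1$ and $f_\lambda=\|Wv\|^2$. For any vectors $p,w$, Cauchy--Schwarz gives
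\begin{equation}\label{eq:cs}
|p^*w|^2\le\|W^{-1}p\|^2\|Ww\|^2=(\|p\|^2+\|Y^*p\|^2/\lambda)\,\|Ww\|^2 .
\end{equation}
For $\psi=\Delta\theta$ with $\theta$ in the cell, we have $|\psi-\psi_i|_\circ\le\eta/m$, and so $\|v(\psi)-v_i\|\le7\eta$. The choice $c=h/x_i$ in~\eqref{eq:ridge} has $Yc-v_i=R_ih/x_i$. Therefore
\begin{equation}\label{eq:up}
f_\lambda(\psi_i)\le\frac{\nu^2+(1+\eta)^2\lambda}{|x_i|^2},\qquad\sqrt{f_\lambda(\psi)}\le\sqrt{f_\lambda(\psi_i)}+7\eta .
\end{equation}
Inequality~\eqref{eq:cs} with $p=g$ and $w=v(\psi)$ gives
\[
f_\lambda(\psi)\ge\frac{(1-8\eta)^2}{(1+\eta)^2+(|x_i|+\nu)^2/\lambda}.
\]
In the two cases of (a), these bounds are $1/4+O(\eta)$ and $2/3-O(\eta)$. This proves (a).

\emph{Convexity.} Under the hypothesis of (b), \eqref{eq:up} gives $f_\lambda(\psi_i)\le(1+2\eta)^2\lambda/|x_i|^2\le4\eta^2$, and $\|Wv\|\le9\eta$ on the cell. Since $Y^*\tilde g=R_i^*\tilde g$, inequality~\eqref{eq:cs} with $p=\tilde g$ gives $\|Wv'(\psi_i)\|\ge m/4$. Hence $\|Wv'\|\ge m/4-O(\eta m)\ge m/5$ on the cell, and there
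\[
f_\lambda''=2\|Wv'\|^2+2\operatorname{Re}\langle Wv'',Wv\rangle\ge2m^2/25-O(\eta m^2)>0 .
\]
As $\theta_i$ is a grid point, the search returns $\psi^*$ with $f_\lambda(\psi^*)\le f_\lambda(\psi_i)$.

\emph{The minimizer is close to $u_i/x_i$.} Bounding each term of~\eqref{eq:ridge} by $f_\lambda(\psi_i)$ gives $\|x_ic\|\le1+2\eta$ and $\|Yc-v(\psi^*)\|\le2\eta$. By~\eqref{eq:dec},
\[
u_i^*(x_ic)=g^*Yc-g^*R_ic=g^*v(\psi^*)+O(\eta)+O(\nu/|x_i|)=1+O(\eta).
\]
It follows that $\|x_ic-u_i\|^2=\|x_ic\|^2+1-2\operatorname{Re}u_i^*(x_ic)=O(\eta)$.

The map $c\mapsto o/\sqrt L$ is a conjugate linear contraction. At $c=u_i$ it gives $o_\ell=e(a_\ell i/n)D_m(\psi_i-\psi^*)$, and the last factor is $1+O(\eta)$. So for the actual $c$, the vector $\overline{x_i}\,e(-ai/n)\,o$ is within rms distance $O(\sqrt\eta)\le\rho$ of $(e(\beta_\ell\theta_i))_\ell$. The decoder returns $\theta_i$.
\end{proof}

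Part (b) has no upper limit on $|x_i|$, so a single scan covers all large magnitudes. Part (a) lets us find a suitable $\lambda$ by probing random cells.

\begin{algorithm}[h]
\caption{$\textsc{Locate}(s,\gamma)$}
\begin{algorithmic}[1]
\State Take the measurement above
\State Form also the band matrices of its first window alone; these define $\Lambda$ and functions $f^{(1)}_\lambda$
\For{$Q=\lceil B/(\eta\gamma s)\rceil$ independent uniform cells, with left endpoint $\phi$}
\State By binary search, find the least $\lambda_0\in\Lambda$ with $f^{(1)}_{\lambda_0}(\Delta\phi)\ge1/2$
\State Run $\textsc{Scan}(\eta^2\lambda_0/4)$
\EndFor
\State \textbf{return} the set $T$ of all reported indices
\end{algorithmic}
\end{algorithm}

The value $\lambda_0$ always exists, because $f^{(1)}_{4M}\ge4/5$.

\begin{lemma}\label{lem:locate}
\textsc{Locate} returns at most $QB/\eta=O(s\gamma^{-7})$ indices in expected time $O(s\gamma^{-7}\tau(s))$. If $(S,E)$ is admissible and $|S|\le s$, the expected number of $i\in S\setminus T$ with $|x_i|^2\ge\gamma E/s$ is at most $3\gamma s$.
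\end{lemma}
\begin{proof}
The magnitude condition is the same as $|x_i|\ge\nu/\eta^2$. Call such an index of $S$ \emph{good} if it is resolved both for the full measurement and for the first window alone. By Lemma~\ref{lem:res}, at most $2\gamma s$ such indices fail to be good, in expectation.

Suppose a probed cell contains the position of a good $j$. Lemma~\ref{lem:scan}(a) and~\eqref{eq:grid} give $|x_j|^2/4\le\lambda_0\le4|x_j|^2$. The scan parameter then lies between $\eta^2|x_j|^2/16\ge\nu^2/\eta$ and $\eta^2|x_j|^2$. So this scan reports every good $i$ with $|x_i|\ge|x_j|$.

Condition on the measurement and order the good indices by increasing magnitude. They occupy distinct cells. The $t$-th one is missed only if no probe hits any of the first $t$ cells, which has probability at most $\exp(-t\eta Q/B)$. The sum over $t\ge1$ is at most $B/(\eta Q)\le\gamma s$.

The measurement takes time $O(BF+L_sB\log B)$. Finding $\lambda_0$ takes $O(\log F)$ linear solves, hence time $O(m\log^3F)=O(BF)$ by Lemma~\ref{lem:la}(b). A scan takes time $O(BF\min\{L_s,\sqrt F\})$ by Lemmas~\ref{lem:la}(c) and~\ref{lem:code}. The bound follows from $B=O(s\gamma^{-3})$ and $Q=O(\gamma^{-4})$.
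\end{proof}

\subsection{Estimating the located values}

The large coefficients that location missed still interfere, so Lemma~\ref{lem:known} does not apply. We fit the filter to the data instead.

\begin{lemma}\label{lem:values}
There is a procedure $\textsc{Values}(T,s,\gamma)$, for $|T|\le s$, that reads one window of length $O(s\gamma^{-3})$ and returns $\chi$ supported on $T$ in time $O(s\gamma^{-4}F)$. If $(S,E)$ is admissible, $T\subseteq S$ and $|S|\le s$, then~\eqref{eq:growth} holds, and the expected number of $i\in T$ with $|x_i-\chi_i|^2>\gamma E/s$ is at most $2\gamma s$.
\end{lemma}
\begin{proof}
Assume $T\ne\emptyset$, and take a measurement with parameters $s,\gamma$ and one window. For $i\in T$ and $\lambda>0$, let $(g_{i,\lambda},\alpha_{i,\lambda})$ minimize
\begin{equation}\label{eq:apes}
\|g^*Y-\alpha u_i^*\|^2+\lambda\|g\|^2\qquad\text{subject to }g^*v_i=1 .
\end{equation}
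Call $\lambda$ \emph{safe} for $i$ if $\|g_{i,\lambda}\|\le2$. Adding the optimality inequalities for two values of $\lambda$ shows that $\|g_{i,\lambda}\|$ is nonincreasing in $\lambda$. The feasible pair $(v_i,0)$ shows that $4M$ is safe. Let $\lambda_i$ be the least safe element of $\Lambda$.

The procedure samples $\lceil1/\gamma\rceil$ independent uniform indices $j\in T$ and finds each $\lambda_j$ by binary search. For each $i$ separated in $T$, it takes the least sampled value $\lambda$ that is safe for $i$, if there is one, and sets $\chi_i=\alpha_{i,\lambda}$. The other entries are zero. Since $\alpha_{i,\lambda}=g_{i,\lambda}^*Yu_i$, inequality~\eqref{eq:growth} applies.

Let $i$ be resolved, with vectors $g,h$. The feasible pair $(g,x_i)$ shows that the minimum in~\eqref{eq:apes} is at most $\nu^2+2\lambda$. So every $\lambda\ge\nu^2$ is safe, and $\lambda_i\le2\nu^2$ by~\eqref{eq:grid}. For any safe $\lambda\le2\nu^2$, the row vector
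\[
g_{i,\lambda}^*Y-\alpha_{i,\lambda}u_i^*=(x_i-\alpha_{i,\lambda})u_i^*+g_{i,\lambda}^*R_i
\]
has norm at most $\sqrt5\nu$. Multiplying it by $h$ gives
\[
|x_i-\alpha_{i,\lambda}|\le(1+\eta)\sqrt5\,\nu+2\nu\le\sqrt{\gamma E/s}.
\]
Thus $\chi_i$ is accurate whenever the sample contains a resolved $j$ with $\lambda_j\ge\lambda_i$. Order the resolved indices of $T$ by decreasing $\lambda_i$. The $t$-th one fails with probability at most $\exp(-t/(\gamma|T|))$, and these bounds sum to at most $\gamma s$. Unresolved indices add at most $\gamma s$ in expectation, by Lemma~\ref{lem:res}.

For the running time, let $p=Yu_i$. Eliminating $\alpha$ turns the objective into $g^*(\Gamma-pp^*)g$, where $\Gamma-pp^*\succeq\lambda I$. So $g_{i,\lambda}$ is a multiple of $(\Gamma-pp^*)^{-1}v_i$. The Sherman--Morrison formula gives it in time $O(m)$ from $p$, $\Gamma^{-1}p$ and $\Gamma^{-1}v_i$. By Lemma~\ref{lem:la}(b), one binary search takes time $O(m\log^3F)$. By Lemma~\ref{lem:la}(a), treating all of $T$ for one $\lambda$ takes time $O(\Delta m^2+sm)$. Both are $O(BF)$.
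\end{proof}

\subsection{Proof of Lemma~\ref{lem:blind}}

\begin{proof}
Let $T=\textsc{Locate}(s,\gamma)$ and $s'=s+QB/\eta=O(s\gamma^{-7})$. Return $\chi=\textsc{Values}(T,s',\gamma^8)$, computed with fresh randomness. The number $s'$ is known in advance, so the windows are nonadaptive. They have length $O(s\gamma^{-31})$, and the expected time is $O(s\gamma^{-39}\tau(s))$.

Apply Lemma~\ref{lem:values} to the admissible pair $(S\cup T,E)$. Let $S'$ consist of the indices counted in Lemmas~\ref{lem:locate} and~\ref{lem:values}. Then $\E|S'|\le3\gamma s+2\gamma^8s'=O(\gamma s)$. Outside $S'$, the energy of $x-\chi$ is at most $\gamma^8E$ on $T$, at most $\gamma E$ on $S\setminus T$, and at most $\|x_{\overline S}\|^2$ elsewhere. So we can take $\xi=2\gamma E$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:clean}}

This step follows the usual constant SNR argument (compare~\cite{PW,IKP}). We give the proof because we need $\log(n/k)$ windows in place of $\log n$.

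\begin{proof}
Let $B=\Theta(k'/\eps)$, with a large implied constant. Take the starts $a_\ell=a+\sigma\beta_\ell$, and decode $(o(a_\ell,\phi))_\ell$ in each cell. This gives a list $T$ of at most $B/\eta$ indices. If $z_i\ne0$, a multiple of the vector for the cell of $\theta_i$ has entries $e(\beta_\ell\theta_i)w_i^{(\ell)}/z_i$, where $w_i^{(\ell)}$ is the estimate of Lemma~\ref{lem:plain} from window $\ell$. By Markov's inequality, $\Pr[i\notin T]=O(E/(B|z_i|^2))$. Hence $\E\|z_{I\setminus T}\|^2=O(k'E/B)$.

Next take $R=4+\lceil\log(B/(\eta k'))\rceil$ fresh independent windows. Since $1/\eps\le n/k$, we have $R=O(L_k)$. For $i\in T$, let $z_i+\zeta_i$ be the median of the $R$ estimates from Lemma~\ref{lem:plain}, taken separately in the real and imaginary parts. Let $V=O(E/B)$ bound the mean squared error of one estimate. Then $\Pr[|\zeta_i|^2>2uV]\le2^Ru^{-R/2}$ for $u\geq 1$. Integration over $u\ge16$ gives $\E\max\{0,|\zeta_i|^2-32V\}\le32V2^{-R}$. Therefore
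\[
\E\max_{A\subseteq T,\ |A|\le3k'}\|\zeta_A\|^2\le96k'V+32V2^{-R}B/\eta=O(k'E/B).
\]

Let $z'$ keep the $2k'$ largest estimates, or all of them if there are fewer. Let $U$ be the set of kept indices and $A=(I\cap T)\setminus U$. If $A\ne\emptyset$, then $|U\setminus I|\ge k'+|A|\ge2|A|$. So in all cases $\|(z+\zeta)_A\|^2\le\frac12\|(z+\zeta)_{U\setminus I}\|^2$. The triangle inequality now gives $\|z_A\|^2\le\|z_{U\setminus I}\|^2+3\|\zeta_{A\cup U}\|^2$. Consequently
\begin{align*}
\|z-z'\|^2&=\|z_{\overline I}\|^2+\|z_{I\setminus T}\|^2+\|z_A\|^2-\|z_{U\setminus I}\|^2+\|\zeta_U\|^2\\
&\le\|z_{\overline I}\|^2+\|z_{I\setminus T}\|^2+4\|\zeta_{A\cup U}\|^2 .
\end{align*}
The last two terms have total mean $O(k'E/B)\le\eps E/20$, and Markov's inequality gives the guarantee. The FFTs and decoding take time $O(BL_k(\log B+\log F))$.
\end{proof}

\appendix

\section{Linear algebra in a band}\label{app:la}

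Let $\mathbf e_0,\dots,\mathbf e_{m-1}$ be the standard basis. Let $Z$ be the shift with $Z\mathbf e_r=\mathbf e_{r+1}$ and $Z\mathbf e_{m-1}=0$. We use the following classical facts.
\begin{description}
\item[(F1)] Let $\Gamma$ be positive definite and specified by $\Gamma-Z\Gamma Z^*=UV^*$, where $U,V\in\C^{m\times d}$. The generalized Schur algorithm computes a triangular factorization of $\Gamma$ in time $O(dm^2)$~\cite{KS}.
\item[(F2)] If also $d=O(1)$, a linear system in $\Gamma$ can be solved in time $O(m\log^2m)$~\cite{BA,Morf}.
\item[(F3)] A polynomial of degree $O(m)$ can be evaluated at $O(m)$ points in time $O(m\log^22m)$~\cite[Chapter~10]{vzGG}.
\item[(F4)] Multiplying $m\times m$ matrices, and inverting positive definite ones, takes time $O(m^{5/2})$~\cite{CW,Strassen}.
\end{description}

\begin{lemma}\label{lem:la}
Let $Y$ be a band matrix with $L$ windows, and let $\Gamma=YY^*+\lambda I$.
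\begin{description}
\item[(a)] After preprocessing in time $O(Lm^2)$, one can compute $f_\lambda(\psi)$ in time $O(m)$ and $\Gamma^{-1}v(\psi)$ in time $O(Lm)$, for any $\psi$. If $L=1$, one can compute $Yu_i$ and $\Gamma^{-1}Yu_i$ in time $O(m)$. The bounds for $\Gamma^{-1}v(\psi)$ also hold, with $L=1$, for any positive definite Toeplitz $\Gamma$.
\item[(b)] If $L=1$, a linear system in $\Gamma$ can be solved in time $O(m\log^2m)$, and $Yu_i$ computed in time $O(m)$, without preprocessing.
\item[(c)] Steps 1 and 2 of a scan take time $O(mF\min\{L_s,\sqrt F\})$ per band.
\end{description}
\end{lemma}
\begin{proof}
For $r,r'\ge1$,
\[
\Gamma_{r,r'}-\Gamma_{r-1,r'-1}=\frac1{m^2L}\sum_\ell\Big(y_\ell(r+m-1)\overline{y_\ell(r'+m-1)}-y_\ell(r-1)\overline{y_\ell(r'-1)}\Big).
\]
The first row and column of $\Gamma$ are found by $L$ convolutions. So in time $O(Lm\log m)$ we obtain $\Gamma-Z\Gamma Z^*=UV^*$ with $d=2L+2$. A Toeplitz matrix has $d=2$. The solver in (b) is now (F2).

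For (a), factor $\Gamma$ by (F1). Each subsequent solve takes time $O(m^2)$. We have $Z\Gamma-\Gamma Z=Z\Gamma\mathbf e_{m-1}\mathbf e_{m-1}^*-UV^*Z$. Hence $O(L)$ solves give matrices $\tilde U,\tilde V$ with $O(L)$ columns such that
\[
\Gamma^{-1}Z-Z\Gamma^{-1}=\tilde U\tilde V^* .
\]
Starting from $\Gamma^{-1}\mathbf e_0$, this identity yields each further column of $\Gamma^{-1}$ in time $O(Lm)$. The diagonal sums of $\lambda\Gamma^{-1}$ are the coefficients of the trigonometric polynomial $f_\lambda$.

The same identity shows that
\[
(I-zZ)w=b\quad\Longrightarrow\quad(I-zZ)\Gamma^{-1}w=\Gamma^{-1}b+z\tilde U\tilde V^*w .
\]
This system is bidiagonal, so $w$ and $\Gamma^{-1}b$ determine $\Gamma^{-1}w$ in time $O(Lm)$. For $w=v(\psi)$ take $z=e(\psi)$, so that $b=\mathbf e_0/\sqrt m$.

If $L=1$ and $z=e(\psi_i)$, then $Yu_i$ is a known multiple of the vector $w_r=\sum_{t<m}y_1(r+t)z^{-t}$. For $r\ge1$ it satisfies $w_r-zw_{r-1}=z^{1-m}y_1(r+m-1)-zy_1(r-1)$. This computes $w$ in time $O(m)$. It also expresses $b$ as a combination of three vectors that do not depend on $i$, whose images under $\Gamma^{-1}$ we precompute. This proves (a) and (b).

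For (c), a core has $O(m)$ cells, each search has $O(L_s)$ steps, and $L=O(L_s)=O(F)$. With $w=\Gamma^{-1}v(\psi^*)$ and $z=e(\psi^*)$,
\begin{equation}\label{eq:out}
o_\ell=m^{-3/2}\sum_{p=0}^{2m-2}y_\ell(p)\sum_{\substack{r+t=p\\0\le r,t<m}}\overline{w_r}\,z^{-t}.
\end{equation}
The inner sums do not depend on $\ell$, and prefix sums compute all of them in time $O(m)$. So part (a) gives the bound $O(L_sm^2)$ per band.

There is a second way to organize the work. Form $UV^*$ by $O(F/m)$ square matrix products, recover $\Gamma$ by summing along diagonals, and invert it by (F4). Run the searches in all cells together, with one application of (F3) per step. Compute all the vectors $w$, and then all the outer sums in~\eqref{eq:out}, by $O(F/m)$ further products. This takes time $O(Fm^{3/2})$. Since $m\le F$, the faster of the two methods proves (c).
\end{proof}

\section{The location code (proof of Lemma~\ref{lem:code})}\label{app:code}

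A \emph{code of range $U$ and tolerance $\rho$} is a list of reals $\xi_1,\dots,\xi_t$, with $t=\Theta(\log2U)$, together with a decoder. The decoder must recover each integer $u\in[0,U)$ from any vector within rms distance $\rho$ of $(e(\xi_\ell u))_\ell$. The \emph{cost} of a code is its expected construction time plus its decoding time.

\paragraph{A slow code.}
Choose $t=\lceil8\ln2U\rceil$ independent uniform multiples of $1/U$ in $[0,1)$. For $0<u<U$, the variable $|1-e(\xi_\ell u)|^2$ lies in $[0,4]$ and has mean $2$. By Hoeffding's inequality its average over $\ell$ is below $1$ with probability at most $\exp(-t/8)$. So with probability at least $1/2$, distinct codewords are at rms distance at least $1$. Check this and resample if necessary. Exhaustive decoding gives tolerance $1/10$ and cost $O(U\log2U)$.

\paragraph{Concatenation.}
Suppose we have codes of every range, with tolerance $\rho\le1/10$ and cost $c(\cdot)$. By the prime number theorem there is $P=\Theta(\log2U)$ such that the $h=\Theta(P/\log P)$ primes in $(P,2P]$ have product $\Pi\ge4U^2$, with $\Pi=2^{O(P)}$. Let $\xi_1,\dots,\xi_t$ be a code of range $2P$. The new code has one block for each of these primes $p$. The block consists of $t$ copies of $1/p$, followed by the nearest multiples $\xi'_\ell$ of $1/p$ to the $\xi_\ell$.

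A block with rms error at most $\rho/10$ determines $u\bmod p$, as follows. Each half has error at most $\rho/7$. The argument of the mean of the first half gives $u/p$ modulo $1$ to within $\rho/28$. So we can find $u_0$ with $u\equiv u_0+u'\pmod p$ for some integer $0\le u'\le\rho p/14$. Multiply the second half by $e(-\xi'_\ell u_0)$. The result is within rms distance $\rho/7+\pi\rho/14\le\rho$ of $(e(\xi_\ell u'))_\ell$, and the inner decoder returns $u'$.

If the whole word has rms error at most $\rho/100$, at most $h/100$ residues are decoded wrongly. We correct them as in~\cite{GRS}. Let $w\in[0,\Pi)$ have the decoded residues, and let $W$ be the product of the primes with wrong residues. Then $W\le(2P)^{h/100}\le\Pi^{1/4}$, and $\Pi$ divides $W(w-u)$. So $(w-u)/\Pi$ is a fraction with denominator at most $\Pi^{1/4}$, at distance less than $1/(2\sqrt\Pi)$ from $w/\Pi$. Only one such fraction exists, and by Legendre's theorem it is a continued fraction convergent of $w/\Pi$. Euclid's algorithm finds it, and hence $u$, with $O(P)$ operations on $O(P)$-bit integers.

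The new code has length $2ht=\Theta(P)$, tolerance $\rho/100$ and cost $O(P\log P+h\,c(2P))$. One application to the slow code gives cost $O(\log^22U)$. A second gives cost $O(\log2U\log\log4U)$ and tolerance $10^{-5}$.

\paragraph{The offsets.}
Use the last code with $U=n/B$, and let $\rho=10^{-6}$. The offsets $\beta_\ell$ are the nearest integers to the numbers $n\xi_\ell$, together with equally many zeros. Suppose that $\kappa o$ is within rms distance $\rho$ of $(e(\beta_\ell\theta))_\ell$. The mean $\mu$ of $o$ over the added zeros satisfies $|\kappa\mu-1|\le\sqrt2\rho$. So on the other half, $o/\mu$ has rms error at most $3\rho$.

Write $\theta=\theta_0+u/n$, where $\theta_0$ is the first grid point of the cell, so that $0\le u<\eta n/B$. The numbers $e(-\beta_\ell\theta_0)o_\ell/\mu$ are within rms distance $3\rho+\pi\eta\le10^{-5}$ of $(e(\xi_\ell u))_\ell$. The decoder returns $u$. \qed

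\section{Subtracting a known vector (proof of Lemma~\ref{lem:sub})}\label{app:sub}

We combine the Taylor expansion method of~\cite{AD} with fast power sums. Given $w$ pairs $(c_j,z_j)$, the sums $\sum_jc_jz_j^d$ for all $0\le d<p$ take time $O((w+p)\log^22p)$. Indeed, they are the first $p$ coefficients of $\sum_jc_j/(1-z_jy)$ as a power series in $y$. For each group of $p$ pairs, add the fractions along a binary tree using FFT multiplication, and then divide the power series~\cite{vzGG}.

After shifting the start of the window, we need $\sum_jc_je(t\theta_j)$ for $0\le t<W$, where $c_j=\chi_je(aj/n)$. Let $p=\lceil F/\log H\rceil$, and note that $\log^22p=O(\sqrt{F/\log H})$. If $W\le p$, the required values are themselves power sums, and we are done.

Otherwise let $N$ be a power of two with $9WH\le Np\le18WH$. Write $\theta_j=b_j/N+\xi_j$ with $b_j\in\Z_N$ and $|\xi_j|\le1/(2N)$. We output
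\[
\sum_{d<p}\frac{(2\pi\mathbf it)^d}{d!}\sum_{b\in\Z_N}e(tb/N)\sum_{j:\,b_j=b}c_j\xi_j^d .
\]
By Taylor's theorem and $p!\ge(p/\mathrm e)^p$, the error is at most $\|\chi\|_1(\pi W/N)^p/p!\le H^{-p}\|\chi\|_1\le2^{-F}\|\chi\|_1$.

The inner sums take time $O((\|\chi\|_0+Np)\log^22p)$. The middle sums are $p$ FFTs of length $N$. For each residue of $t$ modulo $N$, the outer sum is a polynomial in $t$ of degree less than $p$, needed at no more than $p$ points. By (F3) these evaluations take time $O(Np\log^22p)$. Since $Np=O(WH)$, the lemma follows. \qed

\end{document}
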